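\documentclass{article}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conjecture}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bX}{\mathbf{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tN}{\widetilde{\mathcal{N}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\pr}[2]{\langle #1,#2^\vee\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
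\DeclareMathOperator{\Spec}{Spec}

\title{Cohomology Vanishing on Cotangent Bundles of\\
Partial Flag Varieties in Good Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a reductive group over an algebraically closed field of good
characteristic, and let $P$ be a parabolic subgroup. We prove that every
dominant line bundle on $T^*(G/P)$ has vanishing higher cohomology, and that its
module of sections has a good filtration. This settles a problem recorded by
Brion and Kumar, which was known for Borel subgroups, for ample line bundles,
and for $\mathrm{GL}(n)$. The proof adapts the filtrations by shifted costandard
sheaves which Castro uses to prove t-exactness of Hecke operators at generic
L-parameters. We attach such filtrations to every alcove and compare them across
walls. The same argument applies to vector bundles, and proves Broer's vanishing
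conjecture in all types for weights satisfying an explicit inequality. As
applications we show that normalizations of Richardson orbit closures are
Gorenstein in good characteristic, and that the corresponding parabolic
$q$-analogues of weight multiplicity have nonnegative coefficients.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$
whose characteristic is zero or a good prime $p$. Let $P=P_J$ be the standard
parabolic subgroup attached to a set $J$ of simple roots. A character $\lambda$
of $P$ defines a line bundle $\cO(\lambda)$ on $G/P$, and by pullback on the
cotangent bundle $T^*(G/P)$. The cohomology of these line bundles is a basic
tool in the study of nilpotent orbits, since $T^*(G/P)$ maps properly and
generically finitely onto the closure of the Richardson orbit of $P$.

In characteristic zero Broer \cite{Br1,Br2} showed that the higher cohomology
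vanishes when $\lambda$ is dominant. His proof rests on the
Grauert--Riemenschneider theorem, which fails in positive characteristic.
Kumar, Lauritzen and Thomsen \cite{KLT} replaced it by Frobenius splitting. They
obtained the vanishing in good characteristic for all dominant $\lambda$ when
$P$ is a Borel subgroup, and for ample $\lambda$ in general. The remaining
weights, which include $\lambda=0$, are the subject of the following problem.

\begin{conjecture}[see {\cite[\S5.C]{BK}} and \cite{Ta}]\label{BKConj}
In good characteristic, $H^i(T^*(G/P),\cO(\lambda))=0$ for every parabolic
subgroup $P$, every dominant character $\lambda$ of $P$, and every $i>0$.
\end{conjecture}

For $\mathrm{GL}(n)$ the case $\lambda=0$ goes back to Mehta and van der Kallen
\cite{MvdK}, and the full statement was proved by Tange \cite{Ta}. Both
arguments use explicit splittings built from minors. As far as we know, the
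conjecture has remained open for general $G$, even when $\lambda=0$.

There is also a version for vector bundles. If $\lambda$ is any dominant weight,
let $\mathcal V_\lambda$ be the bundle on $T^*(G/P)$ attached to the $P$-module
$\Ind_B^P\lambda$. Broer conjectured that in characteristic zero
$\mathcal V_\lambda$ has no higher cohomology; see \cite{SW}. This is a theorem
of Kato \cite{Ka} in type $A$, where the positivity it implies was proved by
Blasiak, Morse and Pun \cite{BMP}. In other types there are partial results of
Hague \cite{Hag} and Panyushev \cite{Pa}, obtained by twisting with a canonical
bundle.

We treat the two questions together. Write $\rho_J$ for the half sum of the
positive roots spanned by $J$, and set
\[
H^i(J,\lambda):=H^i(G/B,\Sym(\fg/\fp_J)\otimes\lambda).
\]
For dominant $\lambda$ this is $H^i(T^*(G/P),\mathcal V_\lambda)$, by Kempf
vanishing. Our main theorem is the following.

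\begin{thm}[Theorem \ref{MainThm}]\label{IntroMain}
Let $K\subset J$ be sets of simple roots, and let $\lambda$ be a character of
$P_K$ such that $\lambda+\rho_J-\rho_K$ is dominant. Then $H^i(J,\lambda)=0$ for
all $i>0$, and $H^0(J,\lambda)$ has a good filtration.

In particular, taking $K=J$, Conjecture \ref{BKConj} holds for every $G$.
\end{thm}

\begin{rem}
For dominant $\lambda$ one takes $K=\{\alpha\in J:\pr{\lambda}{\alpha}=0\}$. The
hypothesis is then automatic at the simple roots in $J$, and reads
\[
\pr{\lambda}{\alpha}\ \geq\ -\pr{\rho_J-\rho_K}{\alpha}
\qquad\text{for all simple }\alpha\notin J.
\]
The canonical bundle of $G\times^{P_K}(\fg/\fp_J)^*$ is
$\cO(-2\rho_J+2\rho_K)$, so this bound is half of the one given by a canonical
twist. To our knowledge the resulting cases of Broer's conjecture are new
outside type $A$, even in characteristic zero. We do not prove Broer's
conjecture for the dominant weights which violate this inequality.
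\end{rem}

\begin{example}
Let $G$ have type $E_8$, let $J$ have type $E_7$, and let
$\lambda=a\varpi_1+b\varpi_8$ with $a>0$, in Bourbaki's numbering. Then $K$ has
type $D_6$ and $\pr{\rho_J-\rho_K}{\alpha_8}=-\frac{27}{2}+5$. The theorem
applies when $b\geq9$, whereas the canonical twist requires $b\geq 17$. When
$a=0$ the theorem applies for all $b\geq0$.
\end{example}

Our method comes from Castro's work \cite{Ca} on the Fargues--Scholze
correspondence at generic parameters, which extends Hansen's treatment
\cite{Han} of the trivial parameter. Castro considers complexes on a nilpotent
cone that have a finite filtration with graded pieces $\overline\nabla[n]$,
$n\geq0$, where $\overline\nabla$ runs through Bezrukavnikov's costandard
sheaves \cite{Be1}. Such complexes have no cohomology in positive degrees, and
the class is stable under tensoring with representations. This is the source of
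the t-exactness of Hecke operators in \cite[\S4.1]{Ca}. A vanishing theorem is
thereby reduced to keeping track of the signs of shifts in a filtration.

We use the same mechanism on the Springer resolution $\tN=T^*(G/B)$. The usual
costandard sheaves there are obtained by ordering weights by their distance from
a point near the origin. The new step is to move this point. Each sufficiently
general real weight $x$ gives costandard objects $\nabla^x_\mu$, and hence a
class $\cA^x$ of complexes filtered by the $\nabla^x_\mu[n]$ with $n\geq0$. We
prove three facts about these classes.
\begin{enumerate}
\item If $x-x'$ is dominant then $\cA^x\subset\cA^{x'}$
(Proposition \ref{Monotone}).
\item Each $\cA^x$ is stable under tensoring with $G$-modules that have a good
filtration (Proposition \ref{Tensor}).
\item Let $Y_J=G\times^B(\fg/\fp_J)^*\subset\tN$. For suitable $x$ near
$-\rho_J$, the equivariant cohomology on $Y_J$ of an object of $\cA^x$ vanishes
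in positive degrees (Proposition \ref{Restriction}).
\end{enumerate}
The third fact explains the choice of center. The Koszul complex dual to
$\cO_{Y_J}$ only involves weights in the closed ball of radius $|\rho_J|$ about
$-\rho_J$, while line bundles with weights in the open ball have no cohomology
on $Y_J$. For the same reason $\cO(\lambda)$ has the same cohomology on $Y_J$ as
a costandard object centered near $\lambda-\rho_K$. The difference of the two
centers is $\lambda+\rho_J-\rho_K$, and the theorem follows.

Theorem \ref{IntroMain} has the following consequence for nilpotent orbits. In
characteristic zero it is due to Hinich \cite{Hi} and Panyushev \cite{Pa91}, for
all orbits.

\begin{cor}[Corollary \ref{Richardson}]
Under Jantzen's standard hypotheses on $G$, the normalization of the closure of
any Richardson orbit is Gorenstein, and its coordinate ring has a good
filtration. In particular this holds for all even nilpotent orbits.
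\end{cor}

Section 2 reviews the necessary facts about line bundles and the braid group
action on $\tN$, constructs the classes $\cA^x$, and proves (1). Section 3
proves (2), (3) and the main theorem. Section 4 contains the applications. The
appendix supplies a characteristic-free substitute for Bott's theorem for short
weights.

\subsection{Notation}

\begin{itemize}
\item Except in Section \ref{RichSect}, $G$ is semisimple and simply connected.
This loses nothing, since $G/B$ and $\fg/\fp_J$ are unchanged by central
isogenies and central tori.

\item $B$ is a Borel subgroup whose roots are negative, $\bX$ is the weight
lattice, $\Phi^+$ is the set of positive roots, and $W$ is the Weyl group. We
write $\nu\geq\mu$ if $\nu-\mu$ is a sum of positive roots.

\item For a set $J$ of simple roots, $\Phi_J^+$ and $W_J$ are the positive roots
and the Weyl group of the Levi factor of $P_J$. Thus $\pr{\rho_J}{\alpha}=1$ for
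$\alpha\in J$. We write $\rho$ for the half sum of all positive roots.

\item We fix a $W$-invariant inner product on $E=\bX\otimes\mathbb R$. For
$\gamma\in\Phi^+$ and $n\in\mathbb Z$, the hyperplane
$H_{\gamma,n}=\{x:\pr{x}{\gamma}=n\}$ is called a \emph{wall}, and its
\emph{positive side} is $\pr{x}{\gamma}>n$. The components of the complement of
the walls are the \emph{alcoves}.

\item $\tN=G\times^B(\fg/\fb)^*$ and $Y_J=G\times^B(\fg/\fp_J)^*$. The line
bundle on $\tN$ attached to $\mu\in\bX$ is $\cO(\mu)$.

\item All functors on sheaves are derived. We write $\Hom^i(F,F')$ for
$\Hom(F,F'[i])$ in $D^b\mathrm{Coh}^G(\tN)$, and $\Hom^\bullet$ for the sum over
all $i$.

\item $\langle-\rangle$ denotes the thick subcategory generated by a set of
objects, and $\cD=\langle\cO(\mu):\mu\in\bX\rangle$. We write $F\equiv F'$ mod
$\cC$ if $F$ and $F'$ are isomorphic in the Verdier quotient $\cD/\cC$.
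\end{itemize}

\subsection{Attribution}

No theorem of \cite{Ca} is used as an input; what we take from it is the
strategy described above. For $x$ near the origin our objects are the exotic
standard and costandard sheaves of Bezrukavnikov \cite{Be2}, and in that case
Proposition \ref{Tensor} is essentially due to Mautner and Riche \cite{MR}.
Structures on $\tN$ indexed by alcoves and related by positive braids were
introduced by Bezrukavnikov and Mirkovi\'c \cite{BM}. Filtering a derived
category by the distance of weights from a shifted center is a technique of
\v Spenko and Van den Bergh \cite{SVdB} and of Halpern-Leistner and Sam
\cite{HLS}. Exotic sheaves on $T^*(G/P)$ were studied by Achar, Cooney and Riche
\cite{ACR}. Proposition \ref{Restriction} is modeled on the cleanness of the
minimal Iwahori--Whittaker sheaf in \cite{BGMRR}.

\section{Technical foundations}

\subsection{Review of line bundles on the Springer resolution}

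\begin{lem}\label{Directed}
The space $\Hom^\bullet(\cO(\nu),\cO(\mu))$ is finite dimensional. It vanishes
unless $\nu\geq\mu$, and for $\nu=\mu$ it is $k$, in degree zero.
\end{lem}

\begin{proof}
The space is $H^\bullet(B,\Sym(\fg/\fb)\otimes(\mu-\nu))$. The weights of
$\Sym^n(\fg/\fb)$ are sums of $n$ positive roots. By \cite[II.4.10]{Jan}, the
finite dimensional space $H^i(B,\eta)$ vanishes unless $-\eta$ is a sum of
positive roots of total height at least $i$. All three claims follow.
\end{proof}

Any finite set of line bundles $\cO(\nu)$ can therefore be ordered as an
exceptional sequence, and generates an admissible subcategory of $\cD$.

The next theorem is the only place where the proof of the main theorem uses that
the characteristic is good.

\begin{thm}[{\cite[Theorems 2 and 7]{KLT}; \cite{Br1} in characteristic zero}]
\label{KLTThm}
If $\mu$ is dominant, then $H^i(\tN,\cO(\mu))=0$ for $i>0$, and
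$H^0(\tN,\cO(\mu))$ has a good filtration.
\end{thm}

We also use standard facts about good filtrations from \cite[II.4]{Jan}. Modules
with a good filtration have no higher $G$-cohomology, and are closed under
tensor products. A finite dimensional module $M$ has a good filtration if
$H^1(G,N\otimes M)=0$ for all $N$ with a good filtration. Finally, $k[G]$ is an
increasing union of finite dimensional submodules with good filtrations.

\subsection{Review of the braid group action}

Fix a simple root $\alpha$ with reflection $s$. Let $i:Y_\alpha\to\tN$ be the
inclusion and $q:Y_\alpha\to T^*(G/P_\alpha)$ the projection, which is a
$\mathbb P^1$-bundle. Define
\[
\Xi(F):=i_*\big(\cO(\rho-\alpha)\otimes q^*q_*i^*(F\otimes\cO(-\rho))\big).
\]

\begin{thm}[\cite{Ri}, \cite{BR}; see also \cite{MR}]\label{Braid}
There is an autoequivalence $T=T_\alpha$ of $D^b\mathrm{Coh}^G(\tN)$ with the
following properties.
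\begin{enumerate}
\item[i)] $T$ commutes with tensoring by the vector bundle attached to any
finite dimensional $P_\alpha$-module.
\item[ii)] $T\cO\cong\cO$, and $T^{-1}\cO(\varpi)\cong\cO(\varpi-\alpha)$
whenever $\pr{\varpi}{\alpha}=1$.
\item[iii)] For every $F$ there are distinguished triangles
\[
\Xi F\to TF\to F\to\qquad\text{and}\qquad F\to T^{-1}F\to\Xi F\to.
\]
\end{enumerate}
\end{thm}

Here $T$ is the integral transform whose kernel is the structure sheaf of the
union of the diagonal and $Y_\alpha\times_{T^*(G/P_\alpha)}Y_\alpha$. This
kernel lives over $G/P_\alpha$, which gives i). The second isomorphism in ii) is
the Bernstein relation applied to $\cO$, and iii) comes from the two exact
sequences of kernels in \cite[Lemma 6.1.1]{Ri}.

For $\mu\in\bX$, let $\cI(\mu)=\cI(s\mu)$ be generated by the $\cO(\nu)$ with
$\nu\in\mu+\mathbb Z\alpha$ lying strictly between $\mu$ and $s\mu$.

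\begin{lem}\label{Strings}
The categories $\cD$ and $\cI(\mu)$ are stable under $T^{\pm1}$. Let
$m=\pr{\mu}{\alpha}$.
\begin{enumerate}
\item[i)] If $m\geq0$, then $T^{-1}\cO(\mu)\equiv\cO(s\mu)$ and
$T\cO(s\mu)\equiv\cO(\mu)$ mod $\cI(\mu)$.
\item[ii)] If $m<0$, then $T^{-1}\cO(\mu)\equiv\cO(s\mu)$ mod
$\langle\cI(\mu),\cO(\mu)\rangle$, and $T\cO(s\mu)\equiv\cO(\mu)$ mod
$\langle\cI(\mu),\cO(s\mu)\rangle$.
\end{enumerate}
\end{lem}

\begin{proof}
We compute cohomology on the fibers of $q$. The object $\Xi\cO(\mu)$ is zero if
$m=0$. If $m>0$ it is filtered by the sheaves $i_*\cO(\mu-j\alpha)$ with
$1\leq j\leq m$. If $m<0$ it is filtered by the $i_*\cO(\mu+j\alpha)[-1]$ with
$0\leq j<|m|$. Each $i_*\cO(\nu)$ is the cone of a map
$\cO(\nu+\alpha)\to\cO(\nu)$. By Theorem \ref{Braid}(iii), $T^{\pm1}\cO(\mu)$
therefore lies in $\langle\cI(\mu),\cO(\mu),\cO(s\mu)\rangle$. This gives the
stability statements.

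For $m=0$, part i) follows from Theorem \ref{Braid}(i),(ii). Let $m>0$, choose
$\varpi$ with $\pr{\varpi}{\alpha}=1$, and put
$M=\Ind_B^{P_\alpha}(\mu-\varpi)$. Then
\[
T^{-1}(M\otimes\cO(\varpi))\cong M\otimes\cO(\varpi-\alpha).
\]
The bundle $M\otimes\cO(\varpi)$ is filtered by the $\cO(\mu-j\alpha)$ with
$0\leq j<m$, so it is congruent to $\cO(\mu)$ mod $\cI(\mu)$. The right side is
filtered by those with $0<j\leq m$, so it is congruent to $\cO(s\mu)$. Since
$\cI(\mu)$ is stable under $T^{\pm1}$, this proves i).

By Theorem \ref{Braid}(iii), $TF\equiv T^{-1}F$ mod $\langle F\rangle$. Part ii)
now follows from i) applied to $s\mu$.
\end{proof}

\subsection{Exceptional sets centered at a point}

Call $x\in E$ \emph{generic} if the distances $|\nu-x|$, $\nu\in\bX$, are
pairwise distinct. Generic points are the complement of countably many
hyperplanes. They lie on no wall, and they are permuted by $W\ltimes\bX$. For
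generic $x$ put
\[
\cD^x_{<\mu}:=\langle\cO(\nu):|\nu-x|<|\mu-x|\rangle .
\]

\begin{lem}\label{Mutation}
Let $x$ be generic and $\mu\in\bX$. There are objects $\nabla^x_\mu$ and
$\Delta^x_\mu$ of $\cD$, unique up to isomorphism, which are congruent to
$\cO(\mu)$ mod $\cD^x_{<\mu}$ and satisfy
\[
\Hom^\bullet(\cD^x_{<\mu},\nabla^x_\mu)=0=\Hom^\bullet(\Delta^x_\mu,\cD^x_{<\mu}).
\]
They have the following properties.
\begin{enumerate}
\item[i)] $\nabla^x_\mu\equiv\cO(\mu)$ mod
$\langle\cO(\nu):\nu>\mu,\ |\nu-x|<|\mu-x|\rangle$.
\item[ii)] $\Delta^x_\mu\equiv\cO(\mu)$ mod
$\langle\cO(\nu):\nu<\mu,\ |\nu-x|<|\mu-x|\rangle$.
\item[iii)] If $\mu-x$ is dominant then $\nabla^x_\mu=\cO(\mu)$. If it is
antidominant then $\Delta^x_\mu=\cO(\mu)$.
\item[iv)] $\Hom^\bullet(\Delta^x_\lambda,\nabla^x_\mu)$ is $k$, in degree zero,
if $\lambda=\mu$, and vanishes otherwise.
\end{enumerate}
\end{lem}

\begin{proof}
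Uniqueness holds because a Verdier quotient functor is fully faithful on the
right and on the left orthogonal of its kernel.

Let $\cC$ be the category in i). It is admissible, so there is a triangle
$C\to\cO(\mu)\to\nabla^x_\mu\to$ with $C\in\cC$ and
$\Hom^\bullet(\cC,\nabla^x_\mu)=0$. The object $\nabla^x_\mu$ is built from line
bundles of weights $\geq\mu$. By Lemma \ref{Directed} it therefore receives no
maps, in any degree, from $\cO(\nu)$ with $\nu\not\geq\mu$. Hence it is right
orthogonal to all of $\cD^x_{<\mu}$. The construction of $\Delta^x_\mu$ is dual.
This proves existence, i) and ii).

If $\mu-x$ is dominant and $\nu>\mu$, then
\[
|\nu-x|^2=|\mu-x|^2+2(\nu-\mu,\mu-x)+|\nu-\mu|^2>|\mu-x|^2,
\]
so $\cC=0$. The antidominant case is the same, and iii) follows.

If $\lambda\neq\mu$, then either $\Delta^x_\lambda\in\cD^x_{<\mu}$ or
$\nabla^x_\mu\in\cD^x_{<\lambda}$, which gives the vanishing in iv). Finally
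\[
\Hom^\bullet(\Delta^x_\mu,\nabla^x_\mu)=\Hom^\bullet(\cO(\mu),\nabla^x_\mu)
=\Hom^\bullet(\cO(\mu),\cO(\mu))=k,
\]
where the second equality holds because $\Hom^\bullet(\cO(\mu),C)=0$.
\end{proof}

The last computation also gives $\Hom^\bullet(\nabla^x_\mu,\nabla^x_\mu)=k$. So
the $\nabla^x_\mu$, ordered by $|\mu-x|$, form an exceptional set generating
$\cD$. Every $F\in\cD$ thus has a finite filtration with one graded piece
$M_\mu\otimes\nabla^x_\mu$ for each $\mu$, where $M_\mu$ is a graded vector
space. By Lemma \ref{Mutation}(iv), $M_\mu=\Hom^\bullet(\Delta^x_\mu,F)$. The
two conditions in the following definition are therefore equivalent.

\begin{defn}\label{Aisle}
The class $\cA^x$ consists of the objects $F\in\cD$ which have a finite
filtration with graded pieces $\nabla^x_\mu[n]$, $n\geq0$. Equivalently,
$\Hom^i(\Delta^x_\mu,F)=0$ for all $\mu$ and all $i>0$.
\end{defn}

\begin{lem}\label{Moves}
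Let $x$ be generic.
\begin{enumerate}
\item[i)] For $\lambda\in\bX$ we have
$\nabla^x_\mu\otimes\cO(\lambda)\cong\nabla^{x+\lambda}_{\mu+\lambda}$.
\item[ii)] If $\alpha$ is simple and $0<\pr{x}{\alpha}<1$, then
$T_\alpha^{-1}\nabla^x_\mu\cong\nabla^{sx}_{s\mu}$.
\end{enumerate}
The same formulas hold for $\Delta$. In particular these equivalences carry
$\cA^x$ onto $\cA^{x+\lambda}$ and $\cA^{sx}$, respectively.
\end{lem}

\begin{proof}
Part i) is clear. For ii), we claim that for every $\nu\in\bX$,
\begin{equation}\label{Cong}
T^{-1}\cO(\nu)\equiv\cO(s\nu)\ \text{ mod }\cD^{sx}_{<s\nu},\qquad
T\cO(s\nu)\equiv\cO(\nu)\ \text{ mod }\cD^{x}_{<\nu}.
\end{equation}
Let $c=\pr{x}{\alpha}$ and $m=\pr{\nu}{\alpha}$. On the line
$\nu+\mathbb R\alpha$, distances to $x$ are ordered by $|\pr{-}{\alpha}-c|$, and
distances to $sx$ by $|\pr{-}{\alpha}+c|$. At a weight strictly between $\nu$
and $s\nu$, both quantities are at most $|m|-2+c$. Since $c<1$, this is less
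than $|m|-c\leq|m-c|$. So $\cI(\nu)$ lies in both $\cD^{sx}_{<s\nu}$ and
$\cD^x_{<\nu}$. If $m<0$, then also $|m+c|<|m-c|$, so that
$\cO(\nu)\in\cD^{sx}_{<s\nu}$ and $\cO(s\nu)\in\cD^x_{<\nu}$. Now \eqref{Cong}
follows from Lemma \ref{Strings}.

By \eqref{Cong}, $T^{-1}$ maps $\cD^x_{<\mu}$ onto $\cD^{sx}_{<s\mu}$. It
therefore preserves the conditions which characterize $\nabla$ and $\Delta$ in
Lemma \ref{Mutation}.
\end{proof}

For any generic $x$ and simple root $\alpha$, we can translate by a weight to
arrange that $0<\pr{x}{\alpha}<1$, and then apply $T_\alpha^{-1}$. We call this
an \emph{$\alpha$-move}. It replaces the vector $\mu-x$ by $s_\alpha(\mu-x)$.
The same move can be applied to two points which are not separated by any wall
$H_{\alpha,n}$.

\subsection{Crossing walls}

\begin{lem}\label{Constancy}
Let $x,x'$ be generic and $\mu\in\bX$. Suppose that no wall $H_{\gamma,n}$ with
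$n\geq\pr{\mu}{\gamma}$ separates $x$ from $x'$. Then
$\nabla^x_\mu\cong\nabla^{x'}_\mu$. In particular $\nabla^x_\mu$ and $\cA^x$
depend only on the alcove containing $x$.
\end{lem}

\begin{proof}
By hypothesis $\mu-x$ and $\mu-x'$ lie in the same Weyl chamber. We induct on
the number of $\gamma\in\Phi^+$ with $\pr{\mu-x}{\gamma}<0$. If there are none,
both objects are $\cO(\mu)$.

Otherwise choose a simple $\alpha$ with $\pr{\mu-x}{\alpha}<0$. Both points lie
on the positive side of $H_{\alpha,\pr{\mu}{\alpha}}$, so by hypothesis no wall
$H_{\alpha,n}$ separates them. Apply the same $\alpha$-move to both. Since
$s_\alpha$ permutes $\Phi^+\setminus\{\alpha\}$, the hypothesis is preserved and
the number of roots being counted drops by one.
\end{proof}

\begin{prop}\label{Monotone}
Let $x,x'$ be generic, and suppose that $x$ lies on the positive side of every
wall separating $x$ from $x'$. Then $\cA^x\subset\cA^{x'}$. In particular this
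holds if $x-x'$ is dominant.
\end{prop}

\begin{proof}
Using a minimal gallery, we may assume that $x$ and $x'$ lie in adjacent
alcoves, separated by a single wall $H_{\beta,n}$. If $\beta$ is not simple,
choose a simple $\alpha$ such that $s_\alpha\beta$ is a positive root of smaller
height. Applying an $\alpha$-move to both points replaces $\beta$ by
$s_\alpha\beta$ and keeps $x$ on the positive side. We may therefore assume that
$\beta=\alpha$ is simple. After a translation, and by Lemma \ref{Constancy}, we
may also assume that $n=0$ and $x'=sx$. Then $0<\pr{x}{\alpha}<1$.

We show that $\nabla^x_\mu\in\cA^{x'}$ for each $\mu$. Let
$m=\pr{\mu}{\alpha}$.

If $m>0$, then $\nabla^x_\mu\cong\nabla^{x'}_\mu$ by Lemma \ref{Constancy}.

Suppose $m=0$. Since $s\mu=\mu$, the wall $H_{\alpha,0}$ is not the
perpendicular bisector of $\mu$ and another weight. So there is a point $y$ in
the interior of the common face of the two alcoves such that
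$|\nu-y|\neq|\mu-y|$ for all weights $\nu\neq\mu$. Move $x$ and $x'$ close to
$y$ within their alcoves. Then $\cD^x_{<\mu}=\cD^{x'}_{<\mu}$, and again
$\nabla^x_\mu\cong\nabla^{x'}_\mu$.

Suppose $m<0$, and let $F=\nabla^{x'}_{s\mu}$. By the first case
$F\cong\nabla^x_{s\mu}$. Lemma \ref{Moves} then gives
\[
T^{-1}F\cong\nabla^{x'}_\mu,\qquad TF\cong\nabla^x_\mu .
\]
By Theorem \ref{Braid}(iii), $TF$ has a filtration with graded pieces
$T^{-1}F$, $F[1]$ and $F$. All three belong to $\cA^{x'}$.
\end{proof}

\section{Main Theorem}

\subsection{Tensoring with representations}

The following is the counterpart in our setting of \cite[Lemma 4.1.1]{Ca}.

\begin{prop}\label{Tensor}
Let $N$ be a finite dimensional $G$-module with a good filtration. Then
$N\otimes\cA^x\subset\cA^x$ for every generic $x$.
\end{prop}

\begin{proof}
We first show that $N\otimes\cO\in\cA^x$ when $|\pr{x}{\gamma}|<1$ for all roots
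$\gamma$. Given $\mu$, choose $w\in W$ with $w(\mu-x)$ antidominant. Then $w\mu$
is antidominant, since its pairings with the simple coroots are integers less
than $1$. For each simple $\alpha$ and each point $z\in Wx$, Lemma
\ref{Moves}(ii) applies to one of $z$ and $s_\alpha z$. So there is a
composition $b$ of functors $T_\alpha^{\pm1}$ such that
\[
b\Delta^x_\mu\cong\Delta^{wx}_{w\mu}=\cO(w\mu).
\]
By Theorem \ref{Braid}(i),(ii), $b(N\otimes\cO)\cong N\otimes\cO$. Therefore
\[
\Hom^i(\Delta^x_\mu,N\otimes\cO)\cong
H^i\big(G,N\otimes R\Gamma(\tN,\cO(-w\mu))\big).
\]
This vanishes for $i>0$ by Theorem \ref{KLTThm}, so $N\otimes\cO\in\cA^x$.

In general we must show that $N\otimes\nabla^x_\mu\in\cA^x$. Translations and
$\alpha$-moves commute with $N\otimes-$. So we may assume that $\mu-x$ is
dominant, and then that $\mu=0$. Now $\nabla^x_0=\cO$, and $\pr{x}{\gamma}<0$
for all $\gamma\in\Phi^+$. Choose a generic $x'$ with $-1<\pr{x'}{\gamma}<0$ for
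all $\gamma\in\Phi^+$. Every wall separating $x'$ from $x$ has $x'$ on its
positive side. The first paragraph and Proposition \ref{Monotone} give
$N\otimes\cO\in\cA^{x'}\subset\cA^x$.
\end{proof}

\subsection{Restriction to the parabolic locus}

Fix a set $J$ of simple roots. For $F\in\cD$ define
\[
\phi^i(F):=H^i\big(G,R\Gamma(\tN,\cO_{Y_J}\otimes F)\big)
=\Hom^i(\cO_{Y_J}^\vee,F),
\]
where $\cO_{Y_J}^\vee$ is the derived dual. For a finite dimensional $G$-module
$N$ we have
\begin{equation}\label{PhiLine}
\phi^i(N\otimes\cO(\nu))=
H^i\big(G,N\otimes R\Ind_B^G(\Sym(\fg/\fp_J)\otimes\nu)\big).
\end{equation}
If $K\subset J$, then $\fg/\fp_J$ is a $P_K$-module. By the tensor identity and
transitivity of induction,
\begin{equation}\label{Killed}
R\Ind_B^{P_K}\nu=0\quad\Longrightarrow\quad\phi^\bullet(N\otimes\cO(\nu))=0 .
\end{equation}

\begin{prop}\label{Restriction}
Let $\delta\in E$ be strictly dominant and sufficiently small, and suppose that
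$x=-\rho_J+\delta$ is generic. Then $\phi^i(F)=0$ for all $F\in\cA^x$ and all
$i>0$.
\end{prop}

\begin{proof}
Let $\cC=\langle\cO(\nu):|\nu+\rho_J|<|\rho_J|\rangle$. By Lemma \ref{Short} and
\eqref{Killed}, $\cO_{Y_J}^\vee$ is left orthogonal to $\cC$. So $\phi^i(F)$ can
be computed as a Hom group in $\cD/\cC$.

The subbundle $Y_J\subset\tN$ is cut out by the linear functions in
$\fp_J/\fb$, whose weights are the roots in $\Phi_J^+$. The Koszul resolution
shows that $\cO_{Y_J}^\vee$ has a finite filtration with graded pieces
\[
\cO(\mu_S)[-|S|],\qquad \mu_S=-\sum_{\beta\in S}\beta,\qquad S\subset\Phi_J^+ .
\]
By Lemma \ref{Subsets}, $|\mu_S+\rho_J|\leq|\rho_J|$. The pieces for which the
inequality is strict vanish in $\cD/\cC$.

Let $\mu$ be a weight with $|\mu+\rho_J|=|\rho_J|$. For any $\nu$ we have
\[
|\nu+\rho_J|^2-|\mu+\rho_J|^2=|\nu-x|^2-|\mu-x|^2+2(\nu-\mu,\delta).
\]
If $\nu<\mu$ and $|\nu-x|<|\mu-x|$, the right side is negative, so
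$\cO(\nu)\in\cC$. By Lemma \ref{Mutation}(ii), $\cO(\mu)\equiv\Delta^x_\mu$ mod
$\cC$. The closed ball contains finitely many weights, so for small $\delta$ we
also have $\cC\subset\cD^x_{<\mu}$ for every such $\mu$. Thus $\Delta^x_\mu$ is
left orthogonal to $\cC$, and
\[
\Hom^i_{\cD/\cC}(\cO(\mu)[-n],F)\cong\Hom^{i+n}(\Delta^x_\mu,F).
\]
For $F\in\cA^x$, $n\geq0$ and $i>0$ this vanishes by Definition \ref{Aisle}.
Applying this to each graded piece of $\cO_{Y_J}^\vee$ proves the proposition.
\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{MainThm}
Let $K\subset J$ be sets of simple roots. Let $\lambda\in\bX$ satisfy
$\pr{\lambda}{\alpha}=0$ for all $\alpha\in K$, and suppose that
$\lambda+\rho_J-\rho_K$ is dominant. Then $H^i(J,\lambda)=0$ for $i>0$, and each
graded piece of $H^0(J,\lambda)$ has a good filtration.
\end{thm}

\begin{proof}
Choose a small strictly dominant $\delta$ such that both
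\[
x_1=\lambda-\rho_K+\delta\qquad\text{and}\qquad x_2=-\rho_J+\delta
\]
are generic. Let $N$ be a finite dimensional $G$-module with a good filtration.

We claim that
\begin{equation}\label{Replace}
\phi^i(N\otimes\cO(\lambda))\cong\phi^i(N\otimes\nabla^{x_1}_\lambda)
\qquad\text{for all }i.
\end{equation}
By Lemma \ref{Mutation}(i), it suffices to show that
$\phi^\bullet(N\otimes\cO(\nu))=0$ whenever $\nu>\lambda$ and
$|\nu-x_1|<|\lambda-x_1|$. Since $\delta$ is small and $\bX$ is discrete, such aweight satisfies $|\nu-\lambda+\rho_K|\leq|\rho_K|$. As $\nu-\lambda>0$, Lemma
\ref{Short} gives $R\Ind_B^{P_K}(\nu-\lambda)=0$. Because $\lambda$ is a
character of $P_K$, also $R\Ind_B^{P_K}\nu=0$. The claim follows from
\eqref{Killed}.

The difference $x_1-x_2=\lambda+\rho_J-\rho_K$ is dominant. By Propositions
\ref{Tensor} and \ref{Monotone},
\[
N\otimes\nabla^{x_1}_\lambda\in\cA^{x_1}\subset\cA^{x_2}.
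\]
Put $M=R\Ind_B^G(\Sym(\fg/\fp_J)\otimes\lambda)$. Proposition
\ref{Restriction}, together with \eqref{PhiLine} and \eqref{Replace}, gives
\begin{equation}\label{Final}
H^i(G,N\otimes M)=0\qquad\text{for all }i>0.
\end{equation}
Rational cohomology commutes with filtered colimits, so \eqref{Final} also holds
for $N=k[G]$. In that case its left side is $H^i(M)=H^i(J,\lambda)$. This proves
the vanishing.

Now $M$ is the module $H^0(J,\lambda)$. The case $i=1$ of \eqref{Final} says
that each of its graded pieces has a good filtration.
\end{proof}

\section{Applications}

\subsection{Richardson orbit closures}\label{RichSect}

In this subsection $G$ is a connected reductive group satisfying the standard
hypotheses of \cite[\S2.9]{JanN}: its derived group is simply connected, the
characteristic is good, and $\fg$ has a nondegenerate invariant bilinear form.
Then $T^*(G/P)\cong G\times^P\mathfrak u_P$, and orbit maps of nilpotent
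elements are separable. Let $O$ be the Richardson orbit of $P$. The moment map
$T^*(G/P)\to\overline O$ is proper, surjective and generically finite.

\begin{cor}\label{Richardson}
Let $R=H^0(T^*(G/P),\cO)$, and let $R'$ be the normalization of
$k[\overline O]$.
\begin{enumerate}
\item[i)] The map $f:T^*(G/P)\to\Spec R$ is a rational resolution, that is,
$Rf_*\cO=\cO$ and $Rf_*\omega=\omega$.
\item[ii)] The rings $R$ and $R'$ are Gorenstein and have good filtrations.
\end{enumerate}
\end{cor}

\begin{proof}
The map $f$ comes from the Stein factorization of the moment map, so it is
proper and birational. Theorem \ref{MainThm} with $K=J$ and $\lambda=0$ shows
that $Rf_*\cO=\cO$ and that $R$ has a good filtration. The canonical bundle of a
cotangent bundle is trivial. By Grothendieck duality, the dualizing complex of
$R$ is therefore
\[
Rf_*\omega[\dim O]\cong R[\dim O].
\]
This proves i) and the assertions about $R$.

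Choose $e\in O\cap\mathfrak u_P$. The finite extension $R'\subset R$ is
generically separable, of degree $[Z_G(e):Z_P(e)]$. The group $Z_P(e)$ contains
the center of $G$ and the identity component of $Z_G(e)$. So the degree divides
the order of the component group of the centralizer of $e$ in the adjoint group.
That order is divisible only by bad primes, and is thus invertible in $k$.

The normalized trace now exhibits $R'$ as a direct summand of $R$, both as an
$R'$-module and as a $G$-module. Hence $R'$ is Cohen--Macaulay and has a good
filtration. Its canonical module is reflexive, and it is trivialized on $O$ by
the top power of the Kirillov--Kostant form. The complement of $O$ has
codimension at least two, so the canonical module is free.
\end{proof}

\subsection{Parabolic $q$-analogues of weight multiplicity}

Define polynomials $\mathcal P_J(\nu;q)$ by
\[
\prod_{\beta\in\Phi^+\setminus\Phi_J^+}(1-qe^\beta)^{-1}
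=\sum_\nu\mathcal P_J(\nu;q)e^\nu ,
\]
and for dominant $\eta$ put
\[
m^J_{\eta,\lambda}(q):=\sum_{w\in W}(-1)^{\ell(w)}\,
\mathcal P_J\big(w(\eta+\rho)-(\lambda+\rho);q\big).
\]
For $J=\emptyset$ these are Lusztig's $q$-analogues. In type $A$ they are the
generalized Kostka polynomials of \cite{SW}.

\begin{cor}
Let $\lambda$ satisfy the hypotheses of Theorem \ref{MainThm}. The coefficient
of $q^n$ in $m^J_{\eta,\lambda}(q)$ is the multiplicity of $\Ind_B^G\eta$ in a
good filtration of $H^0(G/B,\Sym^n(\fg/\fp_J)\otimes\lambda)$. In particular it
is nonnegative, and the character of this module is the same in all good
characteristics.
\end{cor}

\begin{proof}
By Theorem \ref{MainThm}, the character of the module equals the Euler
characteristic of $\Sym^n(\fg/\fp_J)\otimes\lambda$ on $G/B$. Filter this bundle
by line bundles and apply Weyl's character formula. The coefficient of the
character of $\Ind_B^G\eta$ is then the coefficient of $q^n$ in
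$m^J_{\eta,\lambda}(q)$.
\end{proof}

\appendix

\section{Induction of Short Weights}

In positive characteristic a line bundle on a flag variety can have cohomology
even when its $\rho$-shifted weight is singular, so we cannot appeal to Bott's
theorem. The following two lemmas hold in every characteristic.

\begin{lem}\label{Short}
Let $K$ be a set of simple roots, and let $\nu\in\bX$ satisfy
$|\nu+\rho_K|\leq|\rho_K|$. If $R\Ind_B^{P_K}\nu\neq0$, then
$\nu+\rho_K\in W_K\rho_K$. In particular $|\nu+\rho_K|=|\rho_K|$ and
$\nu\leq0$.
\end{lem}

\begin{proof}
Suppose not. Among the finitely many counterexamples consider those with
$|\nu+\rho_K|$ minimal, and choose one of these which is maximal for $\leq$.

If $\pr{\nu}{\alpha}\geq0$ for all $\alpha\in K$, then $(\nu,\rho_K)\geq0$ and
$|\nu+\rho_K|^2\geq|\nu|^2+|\rho_K|^2$. This forces $\nu=0$, which is not a
counterexample. So there is an $\alpha\in K$ with
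$\pr{\nu+\rho_K}{\alpha}=-m\leq0$.

By \cite[II.5.2]{Jan}, $R\Ind_B^{P_\alpha}\nu=M[-1]$, where the
$P_\alpha$-module $M$ has weights $\nu+j\alpha$ for $1\leq j\leq m$. (Thus $M=0$
if $m=0$.) Since $R\Ind_B^{P_\alpha}M=M$, we get
\[
R\Ind_B^{P_K}\nu\cong(R\Ind_B^{P_K}M)[-1].
\]
Hence $R\Ind_B^{P_K}(\nu+j\alpha)\neq0$ for some $1\leq j\leq m$. If $j<m$, then
$|\nu+j\alpha+\rho_K|<|\nu+\rho_K|$, and $\nu+j\alpha$ is a shorter
counterexample. If $j=m$, then $\nu+m\alpha+\rho_K=s_\alpha(\nu+\rho_K)$, and
$\nu+m\alpha$ is a larger counterexample of the same length. Both contradict the
choice of $\nu$.
\end{proof}

\begin{lem}\label{Subsets}
For every $S\subset\Phi_J^+$ we have
$|\rho_J-\sum_{\beta\in S}\beta|\leq|\rho_J|$.
\end{lem}

\begin{proof}
The vectors in question are the sums $v=\frac12\sum_{\beta\in\Phi_J^+}\pm\beta$,
and $W_J$ permutes them. So we may assume that $\pr{v}{\alpha}\geq0$ for all
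$\alpha\in J$. Since $\rho_J-v$ is a sum of roots in $\Phi_J^+$,
\[
|\rho_J|^2-|v|^2=(\rho_J-v,\rho_J+v)\geq0.\qedhere
\]
\end{proof}

\end{document}
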